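\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}[1]{\|#1\|_{\mathbb T}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Prime values of $a^2+b^8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the polynomial $a^2+b^8$, which takes only $O(X^{5/8})$ values
up to $X$, represents infinitely many primes. The main step is a multilinear
estimate for Gaussian integers whose imaginary part is a fourth power.
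\end{abstract}
\maketitle

\section{Introduction}

Say that a polynomial has density $\lambda$ if it takes $X^{\lambda+o(1)}$
values up to $X$. Few polynomials of density below $1$ are known to represent
infinitely many primes. Friedlander and Iwaniec \cite{FI} treated $a^2+b^4$,
of density $3/4$, and Heath-Brown \cite{HB} treated $a^3+2b^3$, of density
$2/3$. Later examples include $a^2+p^4$ with $p$ prime, due to Heath-Brown
and Li \cite{HBL}, Maynard's incomplete norm forms \cite{May}, and
Merikoski's $a^2+(b^2+1)^2$ \cite{Mer2}. One can reach thinner sequences by
keeping a variable small. In this way Li \cite{Li} obtained the exponent
$43/67$ for $a^3+2b^3$, and Harman and Lewis \cite{HL} obtained $0.619$ for
$a^2+b^2$. See also \cite{Mer3} for $a^2+b^2$ with $b$ in a general sparse
set, and \cite{GMPP} for $a^2+h$ on average over $h$.

Assuming that there are infinitely many exceptional characters, Friedlander
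and Iwaniec \cite{FI2} found primes of the form $a^2+b^6$, and Merikoski
\cite{Mer1} found primes of the form $a^2+b^8$. The latter polynomial has
density $5/8$. We treat it without any hypothesis.

\begin{thm}\label{t:main}
There is an absolute constant $C$ such that, for all large $X$, the interval
$[X,2X]$ contains at least $X^{5/8}(\log X)^{-C}$ primes of the form
$a^2+b^8$.
\end{thm}

\begin{rem}
We use a lower bound sieve, and we restrict $b$ to products of many primes.
The argument does not give an asymptotic formula.
\end{rem}

As in \cite{FI}, factorization in $\ZZ[i]$ leads to the matrix $T(w,z)$ which
detects whether $\operatorname{Im}\bar wz$ is a fourth power. Cauchy's
inequality then produces congruences between two values of $b$. The method of
\cite{HBL}, which multiplies two such values together, handles moduli up to
the square of the range of $b$. Here that would mean $X^{1/4}$, whereas the
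moduli are at least $X^{3/8}$.

We therefore do not try to evaluate the congruence sums. Fixing a divisor of
$b$ splits $T$ into copies of one smaller matrix, indexed by sublattices of
$\ZZ^2$. An induction over the prime factors of $b$ shows that the smaller
matrix has few large singular values. We then show that the restrictions of a
multiplicative convolution to the various sublattices cannot concentrate in
any space of small dimension, apart from a major arc component. This use of an
upper bound for the number of large eigenvalues against a lower bound for a
multiplicity is in the spirit of Sarnak and Xue \cite{SX}. The major arc
component is removed before any use of Cauchy's inequality, as is done with
exceptional characters in \cite{Mer3}.

We now define our sequence. Fix a large integer $J$ and put $Y=X^{1/(2J)}$.
For $1\le i\le J$ let $\cL_i$ be the set of primes $\ell\equiv3\pmod 4$ in
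$(2^{-i-1}Y^{1/4},2^{-i}Y^{1/4}]$, and set
\[\cS_i=\{(\ell_1\cdots\ell_i)^4:\ell_1\in\cL_1,\dots,\ell_i\in\cL_i\},
\qquad \cS=\cS_J.\]
The elements of $\cS_i$ have size $\asymp Y^i$, and
$|\cS_i|\asymp Y^{i/4}(\log X)^{-i}$. Take a smooth $\Psi\ge0$, supported in
$[1,2]$ and not identically zero, and define
\[c(m)=\Psi(m/X)\,\#\{(a,n)\in\ZZ\times\cS:(a,n)=1,\ a^2+n^2=m\},\]
\[X_0=\sum_{n\in\cS}\int\Psi\Big(\frac{t^2+n^2}X\Big)dt\asymp X^{1/2}|\cS|.\]

Some conventions will be in force throughout. We identify $\ZZ[i]$ with
$\ZZ^2$, so that $\det(w,z)=\operatorname{Im}\bar wz$, and call a vector
primitive if its coordinates are coprime. Norms of functions are $\ell^2$
norms, and $\hat\phi(\theta)=\sum_w\phi(w)e(-\theta\cdot w)$. The distance to
the nearest integer point is $\dist{\cdot}$. Put
\[K=\exp\big(\log X/\sqrt{\log\log X}\big),\]
and write $A\lesssim B$ for $A\le K^{O(1)}B$. This notation absorbs
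logarithms and divisor functions, while $K=X^{o(1)}$. Implied constants,
including those in $K^{O(1)}$, may depend on all constants chosen earlier.

\section{The sieve}\label{s:sieve}

We need two kinds of arithmetic information. Let $\varrho(d)$ be the number of
roots of $\nu^2+1\equiv0\pmod d$.

\begin{prop}\label{p:level}
For each $\varepsilon>0$ there is a $\delta=\delta(\varepsilon,J)>0$ such that
\[\sum_{d\le X^{5/8-\varepsilon}}\Big|\sum_{d\mid m}c(m)-
\frac{\varrho(d)}dX_0\Big|\ll X_0X^{-\delta}.\]
\end{prop}

For the second, let $s\in\{1,2\}$ and $\eta,u_1,\dots,u_s>0$. Write
$u=\sum u_i$ and $u_*=\max u_i$, and consider the conditions
\begin{equation}\label{good}
u>3\eta,\qquad 5u+4u_*+4\eta<\tfrac52,\qquad u_*+6\eta<\tfrac58.
\end{equation}
They imply $\eta<1/12$ and $u+2\eta<1/2$. Define major arcs and strips in
$\mathbb R^2/\ZZ^2$ by
\begin{align*}
\fM(W,R)&=\{\theta:\dist{f\theta}\le R/W\text{ for some integer }1\le f\le R\},\\
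\fS(W,R)&=\{\theta:\dist{k\cdot\theta}\le R/W\text{ for some }k\in\ZZ^2,\ 0<|k|\le R\}.
\end{align*}
Finally let $T_i(w,z)=|\cS_i|^{-1}$ if $\det(w,z)\in\cS_i$ and $T_i(w,z)=0$
otherwise, and put $T=T_J$.

\begin{prop}\label{p:multi}
Let $J\ge10^4/\varepsilon$. Suppose that $\eta,u_i\ge\varepsilon$ and that the
two sides of each inequality in \eqref{good} differ by at least $\varepsilon$.
Put
\[U_i=X^{u_i},\quad U=X^u,\quad W^2=X^{1/2+\eta},\quad Z^2=X^{1/2-\eta}.\]
Let $\alpha_0,\dots,\alpha_s,\beta$ be bounded functions on $\ZZ[i]$. Suppose
that $\alpha_0$ and $\beta$ are supported on primitive elements of norms
$\asymp W^2/U$ and $\asymp Z^2$ respectively. For $i\ge1$ suppose that
$\alpha_i$ is supported on elements whose norm is a prime $\asymp U_i$, no such
norm occurring for two values of $i$. Assume that for all fixed $A,B$ we have
\begin{equation}\label{SW}
\hat\beta(\theta)\ll Z^2(\log X)^{-A}\qquad
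\big(\theta\in\fM(Z,(\log X)^B)\big).
\end{equation}
Then the multiplicative convolution $\alpha=\alpha_0*\dots*\alpha_s$ satisfies
\[\sum_{w,z}\alpha(w)\beta(z)T(w,z)\ll_A X^{1/2}(\log X)^{-A}.\]
\end{prop}

Proposition \ref{p:level} is proved in Section \ref{s:level}, and Proposition
\ref{p:multi} in Sections \ref{s:red} to \ref{s:mean}. Here we deduce Theorem
\ref{t:main}. We discard terms of favourable sign as in Harman's sieve
\cite{Har}, and describe integers by their vectors of exponents as in Ford and
Maynard \cite{FM}.

Fix a small $\varpi>0$. A \emph{configuration} is a vector
$x=(x_1\ge\dots\ge x_r\ge\varpi)$ with sum $1$. A square-free $m\le2X$ with no
prime factor below $(2X)^\varpi$ has the configuration
$x(m)=(\log p/\log m)_{p\mid m}$. Summing over such $m$, put
\[\A(f)=\frac{\log X}{\mathfrak cX_0}\sum_mc(m)f(x(m)),\qquad
\I(f)=f(1)+\sum_{r\ge2}\int f(x)\frac{dx_1\cdots dx_{r-1}}{x_1\cdots x_r},\]
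where $\mathfrak c=\prod_p(1-\varrho(p)/p)(1-1/p)^{-1}>0$. The restriction to
square-free $m$ is harmless. Indeed, for each $n$ the number of relevant $a$
with $p^2\mid a^2+n^2$ for some $p\in[X^\varpi,X^{2/5}]$ is
$O(X^{1/2-\varpi}+X^{2/5})$. For larger $p$, each equation $a^2-m'p^2=-n^2$
with $m'\le2X^{1/5}$ has $X^{o(1)}$ relevant solutions.

Call $x$ \emph{degenerate} if $x_r=\varpi$, or some subsum is $1/2$, or two
coordinates not exceeding $1/4$ are equal. Each condition involves a divisor
of size at most about $X^{1/2}$. So Proposition \ref{p:level} and an upper
bound sieve show that the $\theta$-neighbourhood of the degenerate set has
$\A$-mass $O_\varpi(\theta)+o(1)$. Similarly the total mass is $O_\varpi(1)$.

Call $x$ \emph{good} if some of its coordinates have sum $1/2-\eta$, with
$\eta>0$, and one or two of the remaining coordinates can be taken as the
$u_i$ in \eqref{good}. Our sieve weight is
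\[\Omega(x)=\sum_{I:\ \sum_{i\in I}x_i<1/2}(-1)^{|I|},\qquad\text{so that}\quad
\Omega(x(m))=\sum_{d\mid m,\ d<\sqrt m}\mu(d).\]

\begin{lem}\label{l:fund}
We have $\A(\Omega)=\I(\Omega)+O(e^{-1/(20\varpi)})+o(1)$, with an absolute
implied constant.
\end{lem}

\begin{proof}
By the bound near the degenerate set we may replace $d<\sqrt m$ by
$d<\sqrt X$. For each $d$ apply the fundamental lemma of the sieve
\cite[Chapter 6]{OdC} with level $X^{1/10}$. Proposition \ref{p:level} gives
\[\A(\Omega)=\frac{e^{-\gamma}}\varpi\sum_d\frac{\mu(d)\varrho(d)}d
+O(\varpi^{-2}e^{-1/(10\varpi)})+o(1),\]
where $d<\sqrt X$ has no prime factor below $(2X)^\varpi$. The same argument
for all integers in $(X,2X]$ gives this formula for $\I(\Omega)$, with $1$ in
place of $\varrho(d)$. The two sums over $d$ differ by $o(1)$, by the prime
number theorem modulo $4$.
\end{proof}

\begin{lem}\label{l:asymp}
Let $f$ be continuous, with compact support in the set of good non-degenerate
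configurations. If $J$ is large in terms of the support, then
$\A(f)=\I(f)+o(1)$.
\end{lem}

\begin{proof}
By a partition of unity and uniform approximation, we may take
$f=\prod f_i(x_i)$ with smooth $f_i$ supported in short intervals. We may also
replace $x_i$ by $\log p_i/\log X$. Let $I$ be the set of indices with sum
$1/2-\eta$. Our sum becomes $\sum\alpha(m_1)\beta_1(m_2)c(m_1m_2)$, where
$\beta_1$ collects the primes indexed by $I$ and $\alpha$ collects the rest.

Let $F_0$ be the additive convolution of the functions $f_i(x)/x$ for
$i\in I$, and put $\Delta(t)=F_0(\log t/\log X)/\log X$. With
$y=\exp\sqrt{\log X}$, define
\[\beta_2(m)=\frac4\pi\Delta(m)\prod_{p<y}\Big(1-\frac1p\Big)^{-1}
\Big(1-\frac{\chi_4(p)}p\Big)^{-1}\]
if $m$ has no prime factor below $y$, and $\beta_2(m)=0$ otherwise.

Mitsui's theorem \cite{Mit} states that Gaussian primes of norm at most $t$
are equidistributed in sectors and in reduced classes modulo $q\le(\log t)^B$,
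with error $O_{A,B}(t(\log t)^{-A})$. Apply it to each prime in $\beta_1$, and
apply the fundamental lemma to $\beta_2$. It follows that $\beta_1(|z|^2)$ and
$\beta_2(|z|^2)$ both have density $(4/\pi)\Delta(|z|^2)$, shared equally among
the reduced classes modulo $q$, up to an arbitrary logarithmic saving. By
partial summation, \eqref{SW} holds for
$(\beta_1-\beta_2)(|z|^2)|z|^{2it}$ on any dyadic annulus, uniformly for
$|t|\le\log X$. We may restrict to primitive $z$, since this removes a
proportion $O(1/y)$ of the annulus.

If $a+in$ is primitive with odd norm, each ordered factorization of its norm
lifts to a factorization in $\ZZ[i]$, uniquely up to units. Split the variables
dyadically and separate them in $\Psi$ by Mellin inversion. Proposition
\ref{p:multi} then shows that $\beta_1-\beta_2$ contributes $o(X_0/\log X)$.

Since $m_1\le X^{7/12}$, Proposition \ref{p:level} and the fundamental lemma
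show that $\beta_2$ contributes
\[\mathfrak cX_0\sum_{m_1}\frac{\alpha(m_1)\varrho(m_1)}{m_1}\Delta(X/m_1)
+o\Big(\frac{X_0}{\log X}\Big)=\frac{\mathfrak cX_0}{\log X}(\I(f)+o(1)).\]
Here we used $\prod_p(1-\chi_4(p)/p)=4/\pi$.
\end{proof}

We next find the configurations which Lemma \ref{l:asymp} does not cover.

\begin{lem}\label{l:class}
Suppose that $x$ is neither good nor degenerate, that $r\ge2$, and that
$\Omega(x)\ne0$. Then $x_1<1/2$, and $x$ lies in one of the following sets.
\begin{itemize}
\item[$\cR_1$:] $r=3$, $\Omega=-2$, and $x$ is not good.
\item[$\cR_2$:] $r=5$, $\Omega=-2$, $x_1=\frac12-\eta$ with
$\frac{11}{140}\le\eta\le\frac1{10}$, and $x_5\ge\frac32\eta$.
\item[$\cR_3$:] $r=5$, $\Omega=6$, $x_1+x_2=\frac12-\eta$ with
$\frac1{16}\le\eta\le\frac1{10}$, and either $\eta\ge\frac3{44}$ or
$x_3\le3\eta$.
\item[$\cR_4$:] $r=5$, $\Omega=4$, $\frac{15}{32}\le x_3+x_4+x_5\le\frac8{17}$,
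and $22(x_3-x_4)+5(x_4-x_5)\le\frac1{34}$.
\end{itemize}
\end{lem}

\begin{proof}
Clearly $\Omega=0$ if $x_1>1/2$. Taking complements shows that $\Omega=0$ for
even $r$. The case $r=3$ is immediate.

Let $r\ge7$ and $v=x_r$. On pairing $I$ with $I\cup\{r\}$, we see that the
other coordinates split into groups $A$ and $B$ with sums $1/2-\eta$ and
$1/2-\eta'$, where $0<\eta\le\eta'$ and $\eta+\eta'=v$. If $\eta<v/3$ then
\eqref{good} holds with $u=v$.

If $B$ has at least three members, let $y$ be the least, and take $u=v+y>3\eta$.
From $y\le(1/2+\eta-v)/3$, $\eta\le v/2$ and $v\le1/7$ we get
\[5v+9y+4\eta\le\tfrac32+\tfrac{11}2v<\tfrac52,\qquad
y+6\eta\le\tfrac16+\tfrac{17}6v<\tfrac58.\]
In the remaining case $\eta'\le2v/3$, and $A$ has at least four members. Its
least member satisfies $v<y<1/8$, so \eqref{good} holds for $\eta'$ and
$u=v+y$. Thus $x$ is always good when $r\ge7$.

Let $r=5$. Then $\Omega=6-2k$, where $k\le4$ is the number of pairs with sum
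exceeding $1/2$. We may ignore $k=3$.

If $k=0$, put $\eta=1/2-x_1-x_2$ and try $u=x_3$. We have
$1/6+\eta/3\le x_3\le1/4-\eta/2$. The second condition in \eqref{good}
therefore holds. So does the third if $\eta<3/44$, and the first if
$\eta<1/16$. This leaves $\cR_3$.

If $k=1$, put $\eta=1/2-x_1-x_3$, so that $0<2\eta\le x_4+x_5-x_3$, and try
$u=x_4+x_5>3\eta$. Write $\sigma=x_3+x_4+x_5$, $p=x_3-x_4$ and $q=x_4-x_5$.
Failure of the second or third condition gives, respectively,
\[16\sigma-22p-5q\ge\tfrac{15}2\qquad\text{or}\qquad
4\sigma-13p-5q\ge\tfrac{15}8.\]
The latter implies the former, and so $\eta'=1/2-\sigma\in(0,1/32]$. Now try
$\eta'$ with $u=x_2\in[5/32,1/4+\eta'/2]$. Only the second condition can fail,
and then $\eta'\ge1/34$. This leaves $\cR_4$.

If $k=2$, the numbers $\eta=1/2-x_2-x_3$ and $\eta'=1/2-x_1-x_4$ are positive,
and
\[\eta+\eta'=x_5\le x_4<x_3-\eta',\qquad x_3\le1/4-\eta/2.\]
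Hence $3\eta/2+2\eta'<1/4$. If $\eta'\ge6\eta/7$, then $\eta<7/90$, and $\eta$
is admissible with $u=x_4+x_5>3\eta$, because
\[9x_4+5x_5+4\eta<\tfrac94+\tfrac92\eta-4\eta'<\tfrac52,\qquad
x_4+6\eta<\tfrac14+\tfrac{11}2\eta-\eta'<\tfrac58.\]
Otherwise $\eta'<1/15$ and $3\eta'<x_3<1/4-\eta'/2$, so $\eta'$ is admissible
with $u=x_3$.

If $k=4$, put $\eta=1/2-x_1<x_5$. When $x_5<3\eta/2$, we use the subsum
$x_2+x_3+x_4=1/2-(x_5-\eta)$ with $u=x_5$. Otherwise $\eta\le1/10$, and we take
$u=x_4+x_5>3\eta$. Then $9x_4+5x_5+4\eta<7/4+15\eta/2\le5/2$ and
$x_4+6\eta\le1/6+35\eta/6$. This leaves $\cR_2$.
\end{proof}

\begin{lem}\label{l:num}
We have $\I(\cR_1)<0.3751$ and $\I(\cR_2)<0.001$. For large $X$, sufficiently
small neighbourhoods of $\cR_3$ and $\cR_4$ have $\A$-mass less than $0.0388$
and $0.0001$ respectively. The neighbourhoods do not depend on $J$.
\end{lem}

\begin{proof}
We drop the condition $x_r\ge\varpi$. The triples with $x_1<1/2$ have total
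mass
\[\int_{1/3}^{1/2}\log\Big(\frac x{1-2x}\Big)\frac{dx}{x(1-x)}
=\int_{1/2}^1\log\Big(\frac t{1-t}\Big)\frac{dt}t=\frac{\pi^2}{12}.\]
A triple with $x_1=1/2-\eta$ is good if $3\eta<x_3<t(\eta)$, where
\[t(\eta)=\min\big(\tfrac14+\tfrac\eta2,\ \tfrac5{18}-\tfrac{4\eta}9,\
\tfrac58-6\eta\big).\]
Integrate over $x_3$ and use $(1/4-\eta^2)^{-1}\ge4$. The good triples have
mass at least $4(I_1-I_2-I_3)$, where
\begin{align*}
I_1&=\int_0^{5/72}\log\frac{1/2-2\eta}{3\eta}\,d\eta
=\tfrac{13}{72}\log\tfrac{36}{13}+\tfrac5{72}\log\tfrac{24}5-\tfrac14\log2>0.11955,\\
I_2&=\int_{1/34}^{1/16}\log\frac{4+26\eta}{5-8\eta}\,d\eta
\le\tfrac9{272}\log\tfrac{157}{140}<0.0038,\\
I_3&=\int_{1/16}^{5/72}\log\frac{7\eta-1/8}{5/8-6\eta}\,d\eta
\le\tfrac1{144}\log\tfrac{26}{15}<0.0039.
\end{align*}
For $I_2$ we used concavity and the value at the midpoint. Thus
$\I(\cR_1)<\pi^2/12-0.4474<0.3751$.

The volume of $\cR_2$ is at most
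$\int_{11/140}^{1/10}(1/2-5\eta)^3d\eta/144<5\cdot10^{-8}$. On this set
$\prod x_i\ge\frac25(\frac{33}{280})^4>7\cdot10^{-5}$, which gives the second
bound.

For the other two sets, fix the three smallest primes and sieve the cofactor.
With $\sigma=x_3+x_4+x_5$, Proposition \ref{p:level} allows any level below
$X^{5/8-\sigma}$. All five primes exceed the square root of this level. The
linear upper bound sieve therefore bounds the $\A$-mass, up to an arbitrarily
small error, by
\begin{equation}\label{upper}
\int\frac2{5/8-\sigma}\,\frac{dx_3\,dx_4\,dx_5}{x_3x_4x_5},
\end{equation}
taken over the projection of the set.

For fixed $\sigma$, the region $x_5\le x_4\le x_3\le t$ has area
$(3t-\sigma)^2/12$, and on it $x_3x_4x_5\ge t^2(\sigma-2t)$. On $\cR_3$ we have
$\sigma=1/2+\eta$. We take $t=3\eta$ for $\eta<3/44$, and $t=1/4-\eta/2$
otherwise. In both cases $t^2(\sigma-2t)>1/158$. Writing $\tau=1/10-\eta$, we
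find that \eqref{upper} is at most
\begin{align*}
158&\Big(\frac{176}5\int_{1/16}^{3/44}\frac{(8\eta-1/2)^2}{12}d\eta
+\frac{25}{24}\int_0^{7/220}\frac{\tau^2\,d\tau}{1/40+\tau}\Big)\\
&=158\Big(\frac{176}{5\cdot288\cdot22^3}
+\frac{\log(25/11)-56/121}{1536}\Big)<0.0387.
\end{align*}
The projection of $\cR_4$ has volume at most
$(3\cdot544\cdot220\cdot34^2)^{-1}<10^{-8}$. There $x_5>0.15$, so the integrand
is below $4000$.
\end{proof}

We can now prove Theorem \ref{t:main}. Choose $\varpi$ so that the $O$-term in
Lemma \ref{l:fund} is below $0.001$. Take a continuous $0\le\chi\le1$, with
compact support in the good non-degenerate set, and equal to $1$ except very
near its complement. Then choose $J$ so that Lemma \ref{l:asymp} applies to
$\chi\Omega$. Put $\Omega'=(1-\chi)\Omega1_{r\ge2}$. As $\Omega(1)=1$, we have
\[\A(1_{r=1})\ge0.999+\I(\Omega')-\A(\Omega')+o(1).\]
Discard the positive part of $\Omega'$ in $\I$ and the negative part in $\A$.
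If the support of $1-\chi$ was taken close enough to the complement of the
good non-degenerate set, Lemmas \ref{l:class} and \ref{l:num} give
\[\A(1_{r=1})\ge0.998-2(0.3751+0.001)-6(0.0388)-4(0.0001)>0.01.\]
Since $c(p)\ll1$, the theorem follows.

\section{Congruence sums}\label{s:level}

We use the large sieve of Fouvry and Iwaniec \cite{FoI}, which states that
\[\sum_{D<d\le2D}\ \sum_{\nu^2\equiv-1\,(d)}
\Big|\sum_{k\le N}c_ke(\nu k/d)\Big|^2\ll(D+N)\sum_k|c_k|^2.\]

\begin{lem}\label{l:var}
Let $\Phi$ be smooth with compact support, let $A,D\le X$, let
$\cN\subset[1,A]\cap\ZZ$, and let $|c_n|\le1$. Then
\[\sum_{D<d\le2D}\ \sum_{\nu^2\equiv-1\,(d)}\Big|\sum_{n\in\cN}c_n
\Big(\sum_{a\equiv\nu n\,(d)}\Phi\Big(\frac aA\Big)-\frac Ad\hat\Phi(0)\Big)\Big|^2
\le X^{o(1)}A|\cN|.\]
\end{lem}

\begin{proof}
By Poisson summation the inner difference is
\[\sum_{k\ne0}e(k\nu n/d)\int\Phi(td/A)e(-kt)\,dt.\]
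For any $\delta>0$ the terms with $|k|>k_0=X^\delta D/A$ are negligible, and
only $t\ll A/D$ occur. Apply Cauchy's inequality in $t$, and then the large
sieve in the variable $kn$. The result is
$O((A/D)^2(D+k_0A)k_0|\cN|X^\delta)$, as required.
\end{proof}

To prove Proposition \ref{p:level}, note that if $(a,n)=1$, then
$d\mid a^2+n^2$ exactly when $a\equiv\nu n\pmod d$ for a root $\nu$, which is
then unique. After summing over $\nu$ we may drop the condition $(a,n)=1$, at a
total cost $X_0Y^{-1/4}X^{o(1)}$. Separate $a$ and $n$ in $\Psi$ by Fourier
inversion. Lemma \ref{l:var} and Cauchy's inequality bound the remainders for
$d\le D$ by $(DX_0)^{1/2}X^{o(1)}$. This suffices, since $X_0=X^{5/8+o(1)}$.

The lemma also controls row sums. If $w$ is primitive, then $\bar w\mid a+in$
is equivalent to $a\equiv\nu n\pmod{|w|^2}$ for a root $\nu$ determined by $w$.
Each modulus and root arises from four values of $w$. Hence, for
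$\cN\subset[1,W'Z']$ with $W'Z'\le X$, and primitive $|w|\le W'\le X^{1/2}$, we
have
\begin{equation}\label{degree}
\begin{split}
\#\{z:|z|\le Z',\ \det(w,z)\in\cN\}&\ll|\cN|W'Z'|w|^{-2}+E(w),\\
\sum_wE(w)^2&\le X^{o(1)}W'Z'|\cN|.
\end{split}
\end{equation}
The count is zero unless $|w|\ge(\min\cN)/Z'$.

\section{Reduction of Proposition \ref{p:multi} to sums over sublattices}
\label{s:red}

Set
\[Q=X^\eta,\quad W_i^2=Y^iQ,\quad Z_i^2=Y^i/Q,\quad
D=QY^3,\quad F=QY^4,\quad\kappa=Q^{1/2}Y^{-2}.\]
Thus $W=W_J$ and $Z=Z_J$. Let $j$ be the least integer with
$W_j^2\ge Y^{30}\max(Q^5,UQ)$, and put $H=Y^{J-j}$. The hypotheses of
Proposition \ref{p:multi} give $Q\ge Y^{1000}$ and
\begin{equation}\label{sizes}
W_j^2/U^2\le Q^{-1}Y^{-14},\qquad H\ge Q^2,\qquad H^{5/4}\ge DY^2\max U_i.
\end{equation}
The first inequality comes from $u>3\eta$. The second comes from $\eta<1/12$
and $u+2\eta<1/2$. The third comes from the last two conditions in
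\eqref{good}.

From now on $h$ denotes a product of fourth powers of primes from distinct
sets $\cL_i$. These primes are inert in $\ZZ[i]$, so primitive vectors, and the
elements of the support of $\alpha$, are coprime to $h$. Call a lattice
$\Lambda$ \emph{cyclic} if $\ZZ^2/\Lambda$ is cyclic. There are $O(h)$ cyclic
lattices of index $h$. A vector $w$ coprime to $h$ lies in exactly one of them,
namely $\{v:h\mid\det(w,v)\}$. Call $\Lambda$ \emph{$R$-regular} if
$\Lambda=g\ZZ^2$ with $\det g=h$ and $\|g\|\le R\sqrt h$.

\begin{lem}\label{l:lat}
All but $O(h/R^2)$ cyclic lattices of index $h$ are $R$-regular. If
$V^2\ge h$, any $O(h/R^2)$ cyclic lattices of index $h$ together contain
$O(V^2/R^2)$ primitive vectors, and $O(V^2/R)$ vectors coprime to $h$, of
length at most $V$.
\end{lem}

\begin{proof}
An irregular lattice contains a vector with $0<|v|\ll\sqrt h/R$. If
$\gcd(v_1,v_2,h)=d$, then $v$ lies in $O(d)$ cyclic lattices. Summing over $v$
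and the $O(1)$ divisors $d$ gives the first claim.

Each lattice contains $O(1+V^2/h)$ primitive vectors of length at most $V$,
which gives the second. For the third, write a vector as $dv$ with $v$
primitive and $(d,h)=1$. Use the same bound for $d\le R$, and count trivially
for $d>R$.
\end{proof}

If $g\ZZ^2$ is cyclic of index $h$, define $C_g\phi(v)=\phi(gv)$ when $gv$ is
coprime to $h$, and $C_g\phi(v)=0$ otherwise. For each $\ell\in\cL_i$, choose
one matrix $g_i$ as above for each $K$-regular cyclic lattice of index
$\ell^4$. Let $\G_i$ be the set of products $g=g_J\cdots g_{i+1}$. Then
$C_g=C_{g_{i+1}}\cdots C_{g_J}$. The lattices $g\ZZ^2$ are distinct and cyclic,
and for each possible determinant $h$ only $O(h/K^2)$ cyclic lattices are
missed. For a family of functions indexed by such matrices, write
\[\tn{\phi_g}^2=\mathbb E_h\sum_{\det g=h}\|\phi_g\|^2,\]
where $\mathbb E_h$ is the average over the possible determinants. Note that
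$\tn{C_g\phi}\le\|\phi\|$.

\begin{prop}\label{p:sing}
Let $i\le J$ satisfy $Y^{i/4}\ge QY$, and fix $c\ge1$. Restrict $T_i$ to
primitive vectors with $|w|\le K^cW_i$ and $|z|\le K^cZ_i$. There is a matrix
$T'$, with $0\le T'\le T_i$ entrywise, such that
\begin{enumerate}
\item the entries of $T_i-T'$ have sum at most $K^{-c}Y^i$;
\item $\sum_zT'(w,z)\lesssim Q^{-1}$ and $\sum_wT'(w,z)\lesssim Q$, so that
$\|T'\|\lesssim1$;
\item for each fixed $C$, the number of singular values of $T'$ exceeding
$K^{-C}$ is $\lesssim D$.
\end{enumerate}
\end{prop}

If $2R^2<W'$, the set $\fM(W',R)$ is a disjoint union of discs of radius
$R/(fW')$ about the points $a/f$ of exact denominator $f\le R$. Fix a smooth
$0\le m_0\le1$ on $\mathbb R^2$, equal to $1$ on the unit disc and supported in
the disc of radius $2$. For $f\le F$ define Fourier multipliers
\[m(a/f+\xi)=m_0\Big(\frac{fW\xi}{FY}\Big),\qquad
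m^g(a/f+\xi)=m_0\Big(\frac{fWg^{-t}\xi}{FY}\Big),\]
both vanishing away from these points. Here $g^{-t}$ is the inverse transpose.
We use the same symbol for a multiplier and its operator. Put
$\alpha^\sharp=m\alpha$ and $\alpha^\flat=\alpha-\alpha^\sharp$.

The part of $m$ belonging to one disc has a kernel which decays rapidly beyond
$W/Y$. So the corresponding part of $\alpha^\sharp$ is negligible outside a
disc $|w|\ll W$, by an arbitrary power of $X$. We ignore these tails.

\begin{prop}\label{p:major}
We have $\sum_{w,z}\alpha^\sharp(w)\beta(z)T(w,z)\ll_AWZ(\log X)^{-A}$.
\end{prop}

Let $\Pi$ be the projection onto frequencies in $\fM(W_j,F)\cup\fS(W_j,\kappa)$.
In the next two statements $g$ runs over $\G_j$.

\begin{prop}\label{p:desc}
We have
$\tn{C_g\alpha^\flat-(1-m^g)C_g\alpha}+\tn{\Pi C_g\alpha^\flat}\ll Y^{-1/10}W$.
\end{prop}

\begin{prop}\label{p:conv}
Let $L$ be an operator on $\ell^2(\ZZ^2)$ of norm at most $1$ and rank
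$\lesssim D$, with $L\Pi=0$. Then $\tn{LC_g\alpha}\ll K^{-C}W$ for each fixed
$C$.
\end{prop}

To deduce Proposition \ref{p:multi} we need one more estimate.

\begin{lem}\label{l:error}
Let $0\le R\le T$ entrywise, with $R$ supported on $|w|\ll W$, $|z|\ll Z$.
Suppose that its entries with $w$ primitive have sum $O(WZ/K)$. Then
$\sum_w(\sum_zR(w,z))^2\ll Z^2/K$.
\end{lem}

\begin{proof}
By \eqref{degree}, the primitive $w$ contribute
\[\ll Q^{-1}WZ/K+X^{o(1)}WZ/|\cS|\ll Z^2/K.\]
Now let $w=dw'$ with $w'$ primitive and $d>1$. Let $\pi_d$ be the proportion of
$\cS$ divisible by $d$. Apply \eqref{degree} with $W'\asymp W/d$ and
$\cN=\{n/d:n\in\cS,\ d\mid n\}$. These $w$ contribute
$\ll\pi_d^2Z^2+X^{o(1)}\pi_dWZ/|\cS|$. Finally $\sum_d\pi_d\ll1$ and
$\sum_{d>1}\pi_d^2\ll Y^{-1/5}$.
\end{proof}

Take $T'$ from Proposition \ref{p:sing}, with $i=j$ and $c=J+1$. For primitive
$|w|\ll W$ and $|z|\ll Z$ put
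\[T''(w,z)=\mathbb E_h\sum_{g\in\G_j,\ \det g=h}T'(g^{-1}w,g^{-1}z),\]
where non-integral arguments give zero, and put $T''=0$ elsewhere. Then
$0\le T''\le T$. The column sums of $T$ in this range are $O(Q)$. So, for
primitive $z$, Lemma \ref{l:lat} and property (1) show that Lemma
\ref{l:error} applies to $T-T''$. Since $\|\alpha^\flat\|\ll W$, we obtain
\[\sum_{w,z}\alpha^\flat(w)\beta(z)T(w,z)\ll
K^{-1/2}WZ+Z\tn{T'^*C_g\alpha^\flat}.\]

Let $P$ project onto the left singular vectors of $T'$ with singular value
above $1/K$. It has rank $\lesssim D$. In view of Proposition \ref{p:major}, it
suffices to show that $\tn{PC_g\alpha^\flat}\ll K^{-C}W$ for every fixed $C$.
By Proposition \ref{p:desc} we may replace $PC_g\alpha^\flat$ by
$P(1-\Pi)(1-m^g)C_g\alpha$.

The matrices $g/\sqrt H$ and their inverses have norm $\lesssim1$. Hence there
is a set of $\lesssim1$ multipliers $0\le m'\le1$ such that each $m^g$ is
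uniformly within $K^{-C}$ of one of them. Apply Proposition \ref{p:conv}, with a
larger constant, to each operator $P(1-\Pi)(1-m')$. This proves Proposition
\ref{p:multi}.

\section{Proof of Proposition \ref{p:sing}; Counting singular values}

A non-zero entry of $T_i$ has $|z|\gg K^{-c}Z_i$. For given $z$ and $n$, the
solutions of $\det(w,z)=n$ have the form $w_0+tz$, with $t$ in an interval of
length $O(K^{2c}Q)$. This proves the bound for the column sums. The bound for
$\|T'\|$ in (2) is Schur's test. We prove the rest by induction on $i$.

\subsection{The first scale}
Let $i$ be least with $B:=Y^{i/4}\ge QY$, so that $B\le QY^{5/4}$. Apply
\eqref{degree} to $\cS_i$, and form $T'$ by deleting the rows with
$E(w)>|\cS_i|/Q$. Then (2) holds. The deleted entries have sum at most
$X^{o(1)}QY^i/|\cS_i|\le X^{o(1)}Y^{i-1}$, which gives (1).

The diagonal entries of $T'^*T'$ are $\lesssim Q/B\le1/Y$. So (3) will follow
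if the off-diagonal part has squared Hilbert--Schmidt norm $\lesssim D$. This
squared norm is
\[\sum_{z_1\ne z_2}\sum_{w_1,w_2}\ \prod_{k,l=1}^2T'(w_k,z_l).\]
By (2), the terms with $w_1=w_2$ contribute
$\lesssim W_i^2(QB)^{-2}=B^2/Q\le D$.

In the other terms put $n_{kl}=\det(w_k,z_l)$ and $\Delta=\det(z_1,z_2)$. As in
\cite{HBL}, we pass from two ratios to a difference of products. The vectors
are primitive and the $n_{kl}$ are positive, so
\[N:=n_{11}n_{22}-n_{12}n_{21}=\Delta\det(w_1,w_2)\ne0.\]
Given the $n_{kl}$, there are $\lesssim1$ choices for $\Delta$, and
$|\Delta|\gtrsim|N|/W_i^2$. Write $z_2=rz_1+\Delta z'$, with $0\le r<|\Delta|$
and $\det(z_1,z')=1$. Then $n_{k1}r\equiv n_{k2}\pmod\Delta$ for $k=1,2$, which
leaves at most $\gcd(n_{11},n_{12},n_{21},n_{22})$ choices for $r$.

The rows of the matrix $(z_1\ z')\in SL_2(\ZZ)$ lie in a symmetric convex set
of area $\lesssim Z_i^2/|\Delta|$. A symmetric convex set of area $A$ contains
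$O(A)$ bases of $\ZZ^2$. Indeed, after a unimodular change of variables it is
comparable to a box with sides $A_1\le A_2$, where $A_1\gg1$ if there is any
basis. The count is then $\ll\sum_{0<|v|\ll A_1}(1+A_2/|v|)\ll A_1A_2$.

So there are $\lesssim B^8/|N|$ choices for $z_1,z_2$, and these determine
$w_1,w_2$. Write $n_{kl}=(db_{kl})^4$, where $d^4$ is the greatest common
divisor. The contribution of these terms is
\[\lesssim B^{-4}\sum_{d\le B}d^4\sum_{\substack{b_{kl}\asymp B/d\\
b_{11}b_{22}\ne b_{12}b_{21}}}\frac{(B/d)^2}{|b_{11}b_{22}-b_{12}b_{21}|}
\lesssim B^{-4}\sum_{d\le B}d^4(B/d)^4\le D.\]

\subsection{The inductive step}
Let $T'_i$ be the matrix at level $i$ for the constant $5c$. For $h=\ell^4$
with $\ell\in\cL_{i+1}$, let $g$ run over chosen bases of the $K^{3c}$-regular
cyclic lattices of index $h$. On the required range of primitive vectors define
\[T'=\mathbb E_h\sum_gC_g^*T'_iC_g.\]
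Property (2) is inherited. By Lemma \ref{l:lat} the irregular lattices account
for entries with sum $O(K^{-2c}Y^{i+1})$. The entries lost at level $i$ have
sum $O(K^{-5c}Y^{i+1})$. This gives (1).

Put $\lambda=K^{-C-1}$, and let $P$ project onto the left singular vectors of
$T_i'$ with singular value above $\lambda$. As an operator,
$P\le\lambda^{-2}T_i'T_i'^*$. Let $\Lambda'$ be any lattice of index
$h'=\ell'^4$, with $\ell'\in\cL_{i+1}$. If $\det(w,z)=n\in\cS_i$, and both $w$
and $w+tz$ lie in $\Lambda'$, then $h'\mid tn$, and so $h'\mid t$. Thus
$1_{\Lambda'}T_i'$ has column sums $\lesssim Q/Y$, and Schur's test gives
\begin{equation}\label{spread}
\|1_{\Lambda'}P1_{\Lambda'}\|\lesssim1/Y.
\end{equation}

Put $P_h=\sum_gC_g^*PC_g$. Then $0\le P_h\le1$ and $\Tr P_h\lesssim YD$.
Moreover $P_h$ is block diagonal with respect to the cyclic lattices of index
$h$. If $h\ne h'$ and $\Lambda'$ has index $h'$, then so does
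$\{v:gv\in\Lambda'\}$. Hence \eqref{spread} also holds for $P_h$. Summing over
the blocks of $P_{h'}$, we find that
\[\|P_hP_{h'}\|_{HS}^2\le\Tr(P_hP_{h'})\lesssim Y^{-1}\Tr P_{h'}\lesssim D
\qquad(h\ne h').\]

Let $\bar P=\mathbb E_hP_h$. By Cauchy's inequality,
\[\|T'^*\phi\|\le\lambda\|\phi\|+\|T_i'\|\langle\bar P\phi,\phi\rangle^{1/2}.\]
Choose $\mu\gtrsim1$ with $\|T_i'\|\mu^{1/2}\le\lambda$. Let $E$ be the
spectral projection of $\bar P$ for eigenvalues above $\mu$, and let $r$ be its
rank. Then $T'$ has at most $r$ singular values above $2\lambda$. Separating
the terms $h=h'$ gives
\[\mu^2r\le\Tr(E\bar P^2)\le\frac r{|\cL_{i+1}|}
+r^{1/2}\max_{h\ne h'}\|P_hP_{h'}\|_{HS}.\]
Since $|\cL_{i+1}|\ge Y^{1/5}$, we get $r\lesssim D$. This completes the
induction.

\section{Proof of Proposition \ref{p:major}; Major arcs}

Put $R=2FY$, so that $R\le X^{1/8}$ and $R^2\le Z/Y$. Let $\phi_{a/f}$ be the
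part of $\alpha^\sharp$ from the disc about $a/f$, and put
$\phi_f=\sum_a\phi_{a/f}$. Our sum is
\[\int_0^1\sigma(t)B(t)\,dt,\qquad\sigma(t)=\mathbb E_{n\in\cS}e(-nt),\quad
B(t)=\sum_z\beta(z)\widehat{\alpha^\sharp}(tz^\perp),\]
where $z^\perp=(-z_2,z_1)$. Call $t$ major if $t=k/q+\tau$, with $(k,q)=1$,
$q\le R$ and $|\tau|\le C_0R/(qWZ)$. Here $C_0$ is a large constant.

\subsection{Minor $t$}
If $\hat\phi_f(tz^\perp)\ne0$, there are integers $p_1,p_2$ such that both
points $(z_l,p_l)$ lie in the convex set
\[\{(x,p):|x|\ll Z,\ |ftx-p|\le R/W\},\]
of area $O(R/Q)$. If the two points were dependent then, as $z$ is primitive,
they would be $z_l(1,p)$ for an integer $p$, and $t$ would be major. So the set
contains two independent integer points, and hence only $O(R/Q)$ in all. Thus
$O(R^2/Q^2)$ vectors $z$ occur for each $f$ and each minor $t$.

Next, if $\hat\phi_{a/f}(tz^\perp)\ne0$ for some $t$, then taking the scalar
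product with $z$ shows that $a\cdot z$ is congruent modulo $f$ to an integer
of size $O(R/Q)$. This leaves $O(Z^2R/(Qf))$ vectors $z$. For each of them,
\[\int_0^1|\hat\phi_{a/f}(tz^\perp)|^2dt
=\sum_n\Big|\sum_{\det(w,z)=n}\phi_{a/f}(w)\Big|^2\ll Q\|\phi_{a/f}\|^2.\]
Hence $\sum_ff\sum_z\int|\hat\phi_f(tz^\perp)|^2dt\ll RZ^2W^2$. Apply Cauchy's
inequality in $(f,z,t)$, and use $\int|\sigma|^2=1/|\cS|$. The minor $t$
contribute
\[\ll WZ\Big(\frac{R^3\log X}{Q^2|\cS|}\Big)^{1/2}.\]
This saves a power of $X$, since $Q<X^{1/12}$.

\subsection{Major $t$}
Here $tz^\perp$ is near a point of exact denominator $q$, so only $\phi_q$
contributes to $B(t)$. Divide the range into pieces $|\tau|\asymp E/(WZ)$, with
$E$ dyadic and $qE\ll R$. The piece $E=1$ includes all smaller $\tau$. We have
\[|B(t)|^2\ll\|\phi_q\|^2\sum_{|w|\ll W}|\hat\beta(tw^\perp)|^2.\]

We bound the last sum in two ways. With a Fej\'er majorant it is
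$\ll W^2\#\{z,z':\dist{t(z-z')}\le1/W\}$. The condition forces $q\mid z-z'$ and
$|z-z'|\ll Z/E$, so we get $O(W^2Z^4(qE)^{-2})$. Alternatively, splitting $w$
into classes modulo $q$ gives $O(W^2Z^4q^{-2}\nu(q))$, where
\[\nu(q)=Z^{-4}\sum_{a\bmod q}\ \sup_{|\xi|\ll E/Z}|\hat\beta(a/q+\xi)|^2.\]

For $n\in\cS$ the congruence $b^4\equiv n\pmod q$ has
$O(4^{\omega(q)}(q,n)^{3/4})$ solutions. Put
$r(q)=4^{\omega(q)}\mathbb E_n(q,n)^{3/4}$. As $n$ has $O(1)$ divisors,
\begin{equation}\label{roots}
\sum_{q\le R}r(q)^{4/3}q^{-1}\ll(\log X)^{O(1)}.
\end{equation}
Since $qE\ll X^{1/8}$, another use of a Fej\'er majorant gives
\begin{align*}
\sum_{k\bmod q}\int_{|\tau|\ll E/(WZ)}|\sigma(k/q+\tau)|^2d\tau
&\ll\frac{qE}{WZ|\cS|^2}\#\Big\{n\equiv n'\ (q):|n-n'|\le\frac{WZ}E\Big\}\\
&\ll\frac{r(q)(\log X)^J}{WZ}.
\end{align*}
Apply Cauchy's inequality in $(k,\tau)$ and then in $q$. The contribution of a
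given $E$ is
\begin{equation}\label{majE}
\ll WZ(\log X)^J\Big(\sum_{q\le R}\frac{r(q)}q\min\big(E^{-1},E\nu(q)\big)\Big)^{1/2}.
\end{equation}
By \eqref{roots} this is acceptable when $E$ exceeds a large power of $\log X$.

For smaller $E$, let $\nu^*(d)$ be the part of $\nu(d)$ from points of exact
denominator $d$. The discs involved for $d\le R$ are $1/Z$-separated. So the
two-dimensional large sieve gives $\sum_{d\le R}\nu^*(d)\ll1$, and in
particular $\nu(q)\ll1$. Use \eqref{SW} for $d$ up to a large power of
$\log X$, and this bound for larger $d$. We obtain
\[\sum_{q\le R}\frac{\nu(q)}q\ll\log X\sum_{d\le R}\frac{\nu^*(d)}d
\ll_A(\log X)^{-A}.\]
H\"older's inequality and \eqref{roots} now show that \eqref{majE} is
acceptable in this case too.

\section{Proof of Proposition \ref{p:desc}; Passing to sublattices}

We pass from level $J$ to level $j$ one prime at a time. Put
$\kappa_i=\kappa Y^{-(i-j)/3}$, and let $\Pi_i$ project onto
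$\fM(W_i,F)\cup\fS(W_i,\kappa_i)$. Recall that $W_i\ge Q^{5/2}Y^{15}$ for
$i\ge j$. Thus $\fM(W_i,FY^4)$ consists of disjoint discs.

In the next two lemmas $j<i\le J$ and $h=\ell^4$ with $\ell\in\cL_i$. The
matrix $g$ runs over the matrices $g_i$ chosen in Section \ref{s:red}. The
condition $\ell\nmid w$ is periodic modulo $\ell$. So a frequency $\theta$ of
$\phi$ contributes only to the frequencies $g^t(\theta+p/\ell)$ of $C_g\phi$,
with $p\in\ZZ^2$.

\begin{lem}\label{l:comm}
Let $0\le n\le1$ be a multiplier of the form $n(a/f+\xi)=n_f(\xi)$, supported
on $f\le F$ and $|\xi|\lesssim FY/(fW_i)$. Put $n^g(a/f+\xi)=n_f(g^{-t}\xi)$.
Then
\[\tn{C_gn\phi-n^gC_g\phi}^2\ll Y^{-1/5}\|\phi\|^2.\]
\end{lem}

\begin{proof}
If $g^t(\theta+p/\ell)$ lies in the support of $n^g$, then
$\dist{fh\theta}\lesssim FY^2/W_i$ for some $f\le F$. We may therefore assume
that $\hat\phi$ is supported in $\fM(W_i,FY^3)$. Write $\phi=\phi_1+\phi_2$,
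where $\phi_2$ comes from the discs whose denominator is divisible by $\ell$.
Each disc occurs for $O(1)$ primes $\ell$, so the mean of $\|\phi_2\|^2$ is
$O(\|\phi\|^2/|\cL_i|)$.

The matrix $g^t$ preserves denominators prime to $\ell$, whence
$n^g(\phi_1\circ g)=(n\phi_1)\circ g$. The difference between $\phi_1\circ g$
and $C_g\phi_1$ comes from the lattice $g\ZZ^2\cap\ell\ZZ^2$. This has index
$h\ell$ and contains $h\ZZ^2$. The support of $\hat\phi_1$ is disjoint from its
non-trivial translates by $h^{-1}\ZZ^2$, so
\[\|\phi_1\circ g-C_g\phi_1\|^2=\|\phi_1\|^2/(h\ell).\]
The same holds for $n\phi_1$. Summing over the $O(h)$ matrices $g$ proves the
lemma.
\end{proof}

Let $\mathcal Z$ be the set of non-zero multiples of primitive vectors of length
at most $\sqrt Q$.

\begin{lem}\label{l:strip}
Suppose that $\Pi_i\phi=0$, and let $\psi_g$ be the projection of $C_g\phi$
onto frequencies in $\fS(W_{i-1},\kappa_{i-1})$. Then
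\[\tn{\psi_g}^2\ll Y^{-1/5}\|\phi\|^2+\|1_{\mathcal Z}\phi\|^2
+Q|\phi(0)|^2+Q\sum_{|w|>X^{10}}|\phi(w)|^2.\]
\end{lem}

\begin{proof}
We take primitive vectors up to sign. For primitive $k'$ let $\phi_{k'}$ be the
projection of $\phi$ onto
\[S(k')=\{\theta:\dist{qk'\cdot\theta}\le\sqrt Q/W_i
\text{ for some }1\le q\le\sqrt Q/|k'|\}.\]
By Cramer's rule two of these sets meet only inside $\fM(W_i,2Q)$, where
$\hat\phi=0$. Thus the $\phi_{k'}$ are orthogonal.

Split $\psi_g$ into pieces $\psi_{g,k}$ with disjoint Fourier supports, indexed
by primitive $k$. Arrange that each frequency $\theta'$ of $\psi_{g,k}$
satisfies $\dist{dk\cdot\theta'}\le\kappa_{i-1}/W_{i-1}$ for some
$1\le d\le\kappa_{i-1}/|k|$. Write $gk=\ell^ek'$, with $k'$ primitive and
$0\le e\le4$. Each frequency $\theta$ of $C_g^*\psi_{g,k}$ then satisfies
\begin{equation}\label{freq}
\dist{dhk'\cdot\theta}\le\ell^{4-e}\kappa_{i-1}/W_{i-1}
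\end{equation}
for such a $d$. In particular $\theta\in S(k')$, and so
\[\sum_g\|\psi_g\|^2=\sum_{g,k}\langle C_g\phi_{k'},\psi_{g,k}\rangle.\]

If $e<4$, every $w\in g\ZZ^2$ satisfies $\ell\mid\det(w,k')$. We may then
replace $\phi_{k'}$ by its restriction $\phi'_{k',\ell}$ to such $w$.

If $e=4$, then $d|k'|\lesssim\kappa_{i-1}/\sqrt Y$. By \eqref{freq},
$k'\cdot\theta$ is within $\sqrt Q/(qW_i)$ of a fraction whose reduced
denominator $q$ divides $dh$. There is at most one such fraction with
$q\le\sqrt Q$. If $\ell\nmid q$, then $q\mid d$, and
$\dist{dk'\cdot\theta}\le\kappa_{i-1}/(hW_{i-1})$. This puts $\theta$ in
$\fS(W_i,\kappa_i)$, where $\hat\phi=0$. So we may replace $\phi_{k'}$ by its
part $\phi''_{k',\ell}$ with $\ell\mid q$.

For fixed $g$ the map $k\mapsto k'$ is injective. Cauchy's inequality therefore
gives
\[\sum_g\|\psi_g\|^2\le\sum_{k'}\big(\|\phi'_{k',\ell}\|^2+\|\phi''_{k',\ell}\|^2\big).\]
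Now average over $\ell$. Each denominator $q$, and each non-zero value of
$\det(w,k')$ of size at most $X^{11}$, occurs for $O(1)$ primes $\ell$. These
give the first term of the lemma.

The multiplier defining $\phi_{k'}$ depends only on $k'\cdot\theta$, so it acts
as a contraction on each line parallel to $k'$. Hence on the remaining lines we
may replace $\phi_{k'}$ by $\phi$. Summing over the $O(Q)$ vectors $k'$ gives
the other three terms.
\end{proof}

Iterating Lemma \ref{l:comm}, we find for $j\le i\le J$ that
\begin{equation}\label{commute}
\tn{C_g\alpha^\flat-(1-m^g)C_g\alpha}\ll Y^{-1/10}W\qquad(g\in\G_i).
\end{equation}
It remains to show, by downward induction, that
$\tn{\Pi_iC_g\alpha^\flat}\ll Y^{-1/10}W$ over $\G_i$. As $m^g=1$ on
$\fM(W_i,F)$, the major arc frequencies are covered by \eqref{commute}. There
are no strips at level $J$, since $\kappa_J<1$ by \eqref{sizes}.

Assume the bound at level $i$. It suffices to apply Lemma \ref{l:strip} to each
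$\phi_g=(1-\Pi_i)C_g\alpha^\flat$ with $g\in\G_i$, and to check its last three
terms.

On $\mathcal Z$ we may replace $\phi_g$ by $C_g\alpha-m^gC_g\alpha$, using
\eqref{commute} and the inductive hypothesis. The function $C_g\alpha$ is
bounded and is supported on $|v|\lesssim W_i$. So
$\|1_{\mathcal Z}C_g\alpha\|^2\lesssim W_i\sqrt Q$, which is acceptable.

For primitive $|k|\le\sqrt Q$, the support of $m^g$ occupies a proportion
$\lesssim F^2Y/(W_i|k|)$ of any circle on which $k\cdot\theta$ is constant.
Indeed each condition $\dist{f\theta}\lesssim FY/W_i$ holds on a proportion
$\lesssim FY/(W_i|k|)$. Cauchy's inequality on these circles bounds the norm of
the restriction to $\ZZ k$. Summing over $k$, we get
\[\|1_{\mathcal Z}m^gC_g\alpha\|^2\lesssim
\frac{F^2Y\sqrt Q}{W_i}\|C_g\alpha\|^2\le Y^{-6}\|C_g\alpha\|^2.\]

Next, $C_g\alpha^\flat(0)=0$ if $i<J$, while $\alpha^\flat(0)=-\alpha^\sharp(0)$.
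The multipliers $\Pi_i$ and $m$ have supports of measure
$\ll F^3Y^2/W_i^2+\kappa^3/W_i\ll1/(QY)$. So the term at the origin contributes
$O(W^2/Y)$.

Finally the support of $\Pi_i$ has boundary of length $O(X)$. Its kernel
therefore has squared norm $O(X/N)$ outside the disc of radius $N$, and the
terms $|w|>X^{10}$ are negligible. This proves Proposition \ref{p:desc}.

\section{Proof of Proposition \ref{p:conv}; Removing prime factors}

Let $\mathcal H$ be the set of products $(\ell_{j+1}\cdots\ell_J)^4$. A
\emph{frame} is a set of matrices $g$, with $\det g\in\mathcal H$ and
$\|g\|\lesssim\sqrt H$, for which the lattices $g\ZZ^2$ are cyclic and
distinct. We define $\tn{\cdot}_\G$ for any frame $\G$ as before. Put
$B_t=\{v\in\ZZ^2:0<|v|\le X^t\}$. For a non-singular integer matrix $\gamma$ of
norm at most $X$, define $I_\gamma:\ell^2(B_t)\to\ell^2(B_{t+1})$ by
$(I_\gamma\psi)(\gamma v)=\psi(v)$, all other values being zero.

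\begin{lem}\label{l:remove}
Let $1\le l\le s$ and $t\in\{1,2\}$. Let $\alpha'$ be bounded, and supported on
non-zero elements of norm $O(M)$ which are coprime to every $h$, where
$H\le M\le X$. Let $L$ be an operator from $\ell^2(B_{t+1})$ to a Hilbert
space, of norm at most $1$ and rank $\lesssim D$. Given a frame $\G$ and a
constant $C$, there are a frame $\G'$ and an orthogonal projection $L'$ on
$\ell^2(B_t)$, of rank $\lesssim D$, such that
\[\tn{L((\alpha_l*\alpha')\circ g)}_\G^2\ll
U_l\tn{L'(\alpha'\circ g')}_{\G'}^2+K^{-C}U_lM\]
and
\begin{equation}\label{domin}
\|L'\psi\|^2\lesssim U_l^{-1}\sum_\gamma\|LI_\gamma\psi\|^2.
\end{equation}
Here $\gamma$ runs over integer matrices of norm $\lesssim U_l^{1/2}$ whose
determinant is the norm of an element in the support of $\alpha_l$.
\end{lem}

\begin{proof}
Fix a reduced basis for every cyclic lattice with index in $\mathcal H$. Let
$\pi$ run over the support of $\alpha_l$, and regard multiplication by $\pi$ as
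a matrix. For $g\in\G$, the lattice $\{y\in\ZZ^2:\pi y\in g\ZZ^2\}$ is cyclic of
index $\det g$. Let $g'$ be its basis, and put $\gamma=g^{-1}\pi g'$, an
integer matrix of determinant $|\pi|^2$. For fixed $\pi$ the map $g\mapsto g'$
is injective, so we may write $\gamma=\gamma(\pi,g')$. Then
\[a_g:=(\alpha_l*\alpha')\circ g=\sum_\pi\alpha_l(\pi)I_\gamma(\alpha'\circ g').\]
Put $S=\sum_g\|La_g\|^2$ and $\phi_g=L^*La_g$, so that
\[S=\sum_{\pi,g}\alpha_l(\pi)\langle\alpha'\circ g',I_\gamma^*\phi_g\rangle.\]
If $v\in\gamma\ZZ^2$ then $\pi\mid gv$, and this holds for $O(1)$ primes $\pi$
when $v\in B_{t+1}$. Hence $\sum_{\pi,g}\|I_\gamma^*\phi_g\|^2\ll S$.

Let $\G'$ consist of the bases of the $K^C$-regular lattices. By Lemma
\ref{l:lat}, the terms with $g'\notin\G'$ contribute
$O((SK^{-C}U_lM|\mathcal H|)^{1/2})$ to $S$. In the other terms
$\|\gamma\|\lesssim U_l^{1/2}$.

Let $E_\gamma$ be the spectral projection of $I_\gamma^*L^*LI_\gamma$ for
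eigenvalues above $K^{-C}/U_l$. It has rank $\lesssim D$, and
\[\|(1-E_\gamma)I_\gamma^*\phi_g\|^2\le K^{-C}U_l^{-1}\|La_g\|^2.\]
Cauchy's inequality now gives
\begin{equation}\label{Sbound}
S\ll\sum_{\pi,g'}\|E_\gamma(\alpha'\circ g')\|^2+K^{-C}U_lM|\mathcal H|.
\end{equation}

The operator $\bar E=U_l^{-2}\sum_\gamma E_\gamma$ has trace $\lesssim D$. Let
$L'$ be its spectral projection for eigenvalues above $\mu$, where $\mu$ is a
negative power of $K$ to be chosen. Then $L'$ has rank $\lesssim D$ and
satisfies \eqref{domin}. Put
\[\psi_{g'}=(H/M)^{1/2}(1-L')(\alpha'\circ g'),\qquad N=H|\mathcal H|,\]
so that $\|\psi_{g'}\|\lesssim1$ and $|\G'|\ll N$. We claim that
\begin{equation}\label{claim}
\sum_{\pi,g'}\|E_\gamma\psi_{g'}\|^2\lesssim U_lN(\mu+DU_l/N)^{1/2},
\end{equation}
with an implied power of $K$ independent of $\mu$. By \eqref{sizes} we have
$DU_l/N\le1/Y$. So the lemma follows from \eqref{Sbound} and \eqref{claim}, on
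taking $\mu$ small enough.

To prove the claim, we first count coincidences among the matrices $\gamma$.
Let $g'$ and $g''$ have columns $A',B'$ and $A'',B''$, viewed as Gaussian
integers. If $\gamma(\pi,g')=\gamma(\pi,g'')$, taking determinants over $\ZZ[i]$
in the two relations $\pi g'=g\gamma$ gives
\[|\pi|^2\mid\pi^2(A'B''-A''B'),\qquad\text{whence}\qquad
\bar\pi\mid A'B''-A''B'.\]
This allows $O(1)$ primes $\pi$, unless $A'B''=A''B'$. In that case $g''$ is a
unit multiple of $g'$, since the columns of each matrix generate the unit
ideal of $\ZZ[i]$.

Let $\omega=\sum_{g'}\psi_{g'}\psi_{g'}^*$, a positive operator of trace
$\lesssim N$. Let $P$ be any orthogonal projection, and let
$\omega_{\pi,\gamma}$ be the sum of $(P\psi_{g'})(P\psi_{g'})^*$ over those
$g'$ with $\gamma(\pi,g')=\gamma$. Our count of coincidences gives
\begin{align*}
\sum_{\pi,\gamma}\|\omega_{\pi,\gamma}\|_{HS}^2
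&=\sum_{g',g''}|\langle P\psi_{g'},P\psi_{g''}\rangle|^2\,
\#\{\pi:\gamma(\pi,g')=\gamma(\pi,g'')\}\\
&\lesssim\|P\omega P\|_{HS}^2+U_lN.
\end{align*}
Each $\gamma$ occurs with at most eight primes $\pi$, so
$\sum_{\pi,\gamma}\|PE_\gamma P\|_{HS}^2\ll U_l^2\Tr(\bar EP)$. Therefore
\begin{align}
\sum_{\pi,g'}\|E_\gamma P\psi_{g'}\|^2
&=\sum_{\pi,\gamma}\Tr(PE_\gamma P\omega_{\pi,\gamma})\notag\\
&\lesssim U_l\,\Tr(\bar EP)^{1/2}\big(\|P\omega P\|_{HS}^2+U_lN\big)^{1/2}.
\label{piece}
\end{align}

We apply this to $O(\log X)$ spectral projections of $\omega$ which together
cover its range. That range is orthogonal to the range of $L'$. For
eigenvalues in $(N/2r,N/r]$, with $r\le D/\mu$ a power of two, the rank of $P$
is $\lesssim r$. Hence $\Tr(\bar EP)\lesssim\mu r$ and
$\|P\omega P\|_{HS}^2\lesssim N^2/r$. The remaining eigenvalues are
$O(\mu N/D)$. For these we have $\Tr(\bar EP)\lesssim D$ and
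$\|P\omega P\|_{HS}^2\lesssim\mu N^2/D$. In both cases \eqref{piece} has the
size required for \eqref{claim}.
\end{proof}

We now prove Proposition \ref{p:conv}. We have $C_g\alpha=\alpha\circ g$, so we
may restrict $L$ to $\ell^2(B_{s+1})$ and apply Lemma \ref{l:remove} $s$ times.
This gives a frame $\G'$ and a projection $L'$ with
\begin{equation}\label{last}
\tn{LC_g\alpha}^2\ll U\tn{L'(\alpha_0\circ g')}_{\G'}^2+K^{-C}W^2.
\end{equation}
Moreover
\[\|L'\psi\|^2\lesssim U^{-1}\sum_{\|\gamma\|\le G}\|LI_\gamma\psi\|^2,\]
where $\gamma$ is non-singular and $\sqrt U\le G\lesssim\sqrt U$.

When $s=2$, the last bound uses the fact that a matrix $\gamma$ arises
$\lesssim1$ times as a product $\gamma_1\gamma_2$ of the matrices in
\eqref{domin}. Indeed the determinants are distinct primes $p_1,p_2$, so
$\gamma_1\ZZ^2=\gamma\ZZ^2+p_1\ZZ^2$. This lattice has $\lesssim1$ bases of
norm $\lesssim\sqrt{p_1}$.

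The function $\psi=\alpha_0\circ g'$ is supported on primitive vectors with
$V\lesssim|v|\lesssim V$, where $V^2=W_j^2/U\ge QY^{30}$. The range of $L^*$ has
dimension $\lesssim D$, and $\Pi$ vanishes on it. Split $|v|$ dyadically, and
apply Theorem \ref{t:mean} below to an orthonormal basis of this range. To
allow for $GV$ differing from $W_j$, we divide $F$ and $\kappa$ by a power of
$K$. By \eqref{sizes} we have $V/G\le Q^{-1/2}Y^{-7}$, and so
\[\|L'\psi\|^2\lesssim D\Big(\frac1{V^2}+\frac1F+\frac V{\kappa G}
+\frac{V^2}{G^2}\Big)\|\psi\|^2\ll\frac{\|\psi\|^2}Y.\]
Thus the first term on the right of \eqref{last} is $\lesssim W^2/Y$, and the
proposition follows.

\section{A mean value theorem over integer matrices}\label{s:mean}

It remains to prove the following inequality, in which all the parameters are
arbitrary.

\begin{thm}\label{t:mean}
Let $1\le V\le G$ and $F,\kappa\ge1$. Let $\psi$ be supported on primitive
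vectors with $V\le|v|\le2V$. Let $\phi\in\ell^2(\ZZ^2)$, and suppose that
$\hat\phi$ vanishes on $\fM(GV,F)\cup\fS(GV,\kappa)$. Then
\[\sum_{\substack{\gamma\in M_2(\ZZ)\\ \|\gamma\|\le G}}
\Big|\sum_v\psi(v)\phi(\gamma v)\Big|^2\ll
\Big(\frac1{V^2}+\frac1F+\frac V{\kappa G}+\frac{V^2}{G^2}\Big)
G^2\|\phi\|^2\|\psi\|^2.\]
\end{thm}

\begin{proof}
Insert a Fej\'er majorant in each entry of $\gamma$, and express $\phi$ in
terms of $\hat\phi$. The sum is
\[\ll G^4\sum_{v,v'}\iint|\psi(v)\hat\phi(\theta)\psi(v')\hat\phi(\theta')|
\,d\theta\,d\theta',\]
where the variables satisfy
\begin{equation}\label{collide}
\dist{v_l\theta-v_l'\theta'}\le1/G\qquad(l=1,2).
\end{equation}
By symmetry we may replace the integrand by $|\psi(v)\hat\phi(\theta)|^2$.

Fix $v,\theta$ and $v'$. The closed curve $t\mapsto tv'$ spends time
$O(G^{-2}+(GV)^{-1})$ in any disc of radius $O(1/G)$. Applying this to each
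coordinate, we see that $\theta'$ lies in a set of measure $O((GV)^{-2})$.

Eliminating $\theta'$ from \eqref{collide} gives $\dist{\Delta\theta}\le4V/G$,
where $\Delta=\det(v,v')$. Each $\Delta$ arises from $O(1)$ vectors $v'$. It
therefore suffices to show that, for $\theta\notin\fM(GV,F)\cup\fS(GV,\kappa)$,
the convex body
\[\{(\Delta,p)\in\mathbb R\times\mathbb R^2:|\Delta|\le4V^2,\
|\Delta\theta-p|\le4V/G\}\]
contains
\begin{equation}\label{count}
\ll1+\frac{V^2}F+\frac{V^3}{\kappa G}+\frac{V^4}{G^2}
\end{equation}
integer points.

Let $\lambda_1\le\lambda_2\le\lambda_3$ be its successive minima. Minkowski's
second theorem gives $\lambda_1\lambda_2\lambda_3\asymp G^2/V^4$. So the number
of integer points is
\[\ll\prod_{l=1}^3(1+\lambda_l^{-1})\ll1+\lambda_1^{-1}+(1+\lambda_3)V^4/G^2.\]

Consider a point attaining $\lambda_1$. If $\Delta=0$ then $\lambda_1\gg1$.
Otherwise $|\Delta|\ll\lambda_1V^2$ and
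$\dist{\Delta\theta}\ll\lambda_1V^2/(GV)$. Since $\theta\notin\fM(GV,F)$, this
forces $\lambda_1V^2\gg F$.

By Mahler's transference theorem there is a non-zero
$(k,n)\in\ZZ^2\times\ZZ$ with
\[|k|\ll\frac G{V\lambda_3},\qquad|k\cdot\theta-n|\ll\frac1{V^2\lambda_3}.\]
If $k=0$ then $\lambda_3\ll1$. Otherwise $\theta\notin\fS(GV,\kappa)$ forces
$\lambda_3\ll G/(\kappa V)$. These bounds give \eqref{count}, and the theorem
follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{FM} K. Ford and J. Maynard, \emph{On the theory of prime producing
sieves}, arXiv:2407.14368.
\bibitem{FoI} \'E. Fouvry and H. Iwaniec, \emph{Gaussian primes}, Acta Arith.
79 (1997), 249--287.
\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{The polynomial $X^2+Y^4$
captures its primes}, Ann. of Math. 148 (1998), 945--1040.
\bibitem{FI2} J. Friedlander and H. Iwaniec, \emph{The illusory sieve}, Int. J.
Number Theory 1 (2005), 459--494.
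\bibitem{OdC} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer.
Math. Soc., 2010.
\bibitem{GMPP} L. Grimmelt, J. Merikoski, M. Pandey and A. Pascadi,
\emph{Primes and the M\"obius function over quadratic polynomials},
arXiv:2610.41356.
\bibitem{Har} G. Harman, \emph{Prime-Detecting Sieves}, Princeton Univ. Press,
2007.
\bibitem{HL} G. Harman and P. Lewis, \emph{Gaussian primes in narrow sectors},
Mathematika 48 (2001), 119--135.
\bibitem{HB} D. R. Heath-Brown, \emph{Primes represented by $x^3+2y^3$}, Acta
Math. 186 (2001), 1--84.
\bibitem{HBL} D. R. Heath-Brown and X. Li, \emph{Prime values of $a^2+p^4$},
Invent. Math. 208 (2017), 441--499.
\bibitem{Li} X. Li, \emph{Prime values of a sparse polynomial sequence}, Duke
Math. J. 171 (2022), 101--208.
\bibitem{May} J. Maynard, \emph{Primes represented by incomplete norm forms},
Forum Math. Pi 8 (2020), e3.
\bibitem{Mer1} J. Merikoski, \emph{Exceptional characters and prime numbers in
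sparse sets}, arXiv:2108.01355.
\bibitem{Mer2} J. Merikoski, \emph{The polynomials $X^2+(Y^2+1)^2$ and
$X^2+(Y^3+Z^3)^2$ also capture their primes}, arXiv:2112.03617.
\bibitem{Mer3} J. Merikoski, \emph{On Gaussian primes in sparse sets},
arXiv:2302.11331.
\bibitem{Mit} T. Mitsui, \emph{Generalized prime number theorem}, Japan. J.
Math. 26 (1956), 1--42.
\bibitem{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of
automorphic representations}, Duke Math. J. 64 (1991), 207--227.
\end{thebibliography}

\end{document}
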